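\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.54cm]{geometry}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\cl}{c_\mathrm{lin}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{thm}{Theorem}
\newtheorem{hyp}{Hypothesis}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\Large\bf Pushed or pulled, never slower: a global dichotomy for\\[2pt] front invasion without comparison principles}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the linear spreading speed is a lower bound for the speed at which an unstable state is invaded, with no comparison principle, no sign condition on the nonlinearity, and no assumption on the dynamics in the wake. The result covers all nonzero initial data supported on a half-line for complex second-order and real fourth-order equations. For parabolic systems of any order it covers generic steep data and, under a nonresonance condition, step-like data. Every such bounded solution either spreads at exactly the linear speed or is pushed. In particular, the cubic complex Ginzburg--Landau equation spreads at the linear speed for all parameters, including those with a chaotic wake. We also prove a converse to the marginal stability conjecture in the leading edge, and show that whenever pushed speeds tend to the linear speed, the limiting equation has an entire solution with a purely exponential bound on its tail.
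\end{abstract}

\section{Introduction}

A localized perturbation of an unstable state grows and spreads. The linearized equation predicts a speed $\cl$, and invasion processes are sorted into two classes: \emph{pulled} ones travel at speed $\cl$, and \emph{pushed} ones travel faster \cite{DL,vS,review}. This classification takes for granted that nothing slower can occur. The claim is supported by heuristic arguments and by many simulations \cite{vS}. It is a theorem for large classes of equations that preserve order or positivity \cite{AW,WLL,Girardin}, where the solution can be bounded from below. Most pattern-forming models have neither property. Their solutions oscillate, and the large-amplitude dynamics in the wake act on the leading edge as an unknown forcing that could cancel the growing modes. Such cancellation does happen: there are standing pulses on an unstable background with arbitrarily steep exponential tails; see Section~\ref{s:app}.

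Model-independent results without comparison principles have been of two kinds. Collet and Eckmann \cite{CE} proved upper bounds on the speed for the Swift--Hohenberg and related equations. More recent work starts from a given front with suitable spectral properties. Avery and Scheel \cite{AS} and Avery \cite{Avery} showed that a marginally stable pulled front attracts some steep data, and Avery, Carter and de Rijk \cite{ACR} did so for pushed pattern-forming fronts. Avery, Holzer and Scheel \cite{AHS} showed that pushed fronts bifurcate from a pulled front when the coefficient $\alpha$ in its tail $(\alpha x+\beta)e^{-\eta_*x}$ vanishes. These results are local near the front. They do not constrain other initial data, or invasion processes that are not described by a coherent front.

We take a global point of view and assume nothing about existence or stability of fronts. We show that
\begin{itemize}
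\item invasion is never slower than the linear prediction;
\item a coherent front that attracts the solution must have a pulled or a pushed tail;
\item the loss of the factor $x$ in the tail, assumed in \cite{AHS}, is necessary for pushed speeds to approach $\cl$, once fronts are understood as entire solutions.
\end{itemize}
The central result, made precise in Theorems~\ref{t:lower} and~\ref{t:dich}, reads informally as follows.

\medskip\noindent\textbf{Theorem} (Pushed or pulled). \emph{Whatever the nonlinearity, a solution starting from admissible steep data reaches a fixed amplitude, at arbitrarily late times, ahead of every ray $x=ct$ with $c<\cl$. If it is bounded and not pushed, then the invaded region expands at exactly the speed $\cl$.}

\paragraph{Setup.}
We consider
\begin{equation}\label{e:pde}
u_t=\cP(\partial_x)u+N(Ju),\qquad \cP(\partial_x)=\sum_{j=0}^{2m}P_j\partial_x^j,\qquad Ju=(u,\partial_xu,\dots,\partial_x^ru),
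\end{equation}
for $x\in\R$, with $0\le r<2m$ and with $u$ in $\R^n$ or $\C^n$. The $P_j$ are real or complex matrices, respectively, and all eigenvalues of $(-1)^mP_{2m}$ have negative real part. The nonlinearity is locally Lipschitz and satisfies $N(U)=O(|U|^p)$ as $U\to0$, for some $p>1$. A \emph{solution} is a mild solution on $t\geq0$ with $Ju$ bounded on each strip $\R\times[0,T]$. It is \emph{bounded} if the bound does not depend on $T$. An \emph{entire} solution is defined for all $t\in\R$.

\paragraph{The leading edge and the linear spreading speed.}
The linearized equation has modes $e^{\lambda t-zx}$, where $\lambda$ is an eigenvalue of $A(z):=\cP(-z)$. Its growth rate in the weight $e^{\eta x}$ is
\begin{equation}\label{e:Lambda}
\Lambda(\eta)=\max\{\Re\lambda:\ \lambda\in\operatorname{spec}A(z),\ \Re z=\eta\}.
\end{equation}
This function is convex and grows like $\eta^{2m}$; see Lemma~\ref{l:kernel}.

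\begin{hyp}[Linear spreading speed]\label{h:1}
We have $\Lambda(0)>0$. The minimum $\cl:=\min_{\eta>0}\Lambda(\eta)/\eta$ is attained at a point $\eta_*$ where $\Lambda$ is differentiable, and the maximum in \eqref{e:Lambda} for $\eta=\eta_*$ is attained at an algebraically simple eigenvalue.
\end{hyp}

This hypothesis is in force throughout. Passing to a moving frame, we may and do assume $\cl>0$. For $c\ge\cl$ we write $\eta_+(c)$ for the largest root of $\Lambda(\eta)=c\eta$, so that $\eta_+(\cl)=\eta_*$ by Lemma~\ref{l:geom}. For statements about tails we use the generic version of Hypothesis~\ref{h:1}. It is the assumption on the leading edge made in \cite{AS,Avery}, except that oscillations are allowed.

\begin{hyp}[Simple double roots]\label{h:2}
For $\eta=\eta_*$ the maximum in \eqref{e:Lambda} is attained at finitely many pairs $(\lambda_l,z_l)$, $z_l=\eta_*+\ri k_l$. Each $\lambda_l$ is simple and continues as
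\[
\lambda_l(z)=\cl z+\ri\omega_l+D_l(z-z_l)^2+O(|z-z_l|^3),\qquad \Re D_l>0 .
\]
We denote a holomorphic choice of eigenvector by $e_l(z)$.
\end{hyp}

\paragraph{Pinching, resonances, and initial data.}
Let $\Sigma$ be the Riemann surface of pairs $(\lambda,z)$ such that $\lambda$ is a simple eigenvalue of $A(z)$, and let $\Pi(\lambda,z)$ be the spectral projection. Set $\bar\Lambda(\eta)=\cl\eta$ for $\eta\le\eta_*$ and $\bar\Lambda(\eta)=\Lambda(\eta)$ for $\eta\geq\eta_*$. The \emph{nonresonant region}
\[
\cR=\{(\lambda,z)\in\Sigma:\ \Re z>\eta_*,\ \Re\lambda>p\,\bar\Lambda(\Re z/p)\}
\]
consists of modes that outgrow the nonlinear terms of any solution that is not pushed. Let $\Omega$ be the set of points of $\cR$ from which there is a path in $\cR$ along which $\Re z\to\eta_*$. It is a union of components of $\cR$, and we will see that $\sup_\Omega\Re z\ge p\eta_*$. The following condition is used only for step-like data in systems.

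\begin{hyp}[Nonresonant pinching]\label{h:3}
There is a sequence of points $(\lambda,z)\in\Omega$ along which $\Re z\to\infty$ and $\liminf \Re\lambda/\big(p\Lambda(\Re z/p)\big)>1$. We let the row vector $e_\mathrm{ad}$ be a limit point of the corresponding unit left eigenvectors.
\end{hyp}

Formally setting $p=\infty$ gives the classical pinching condition. Lemma~\ref{l:geom} shows that Hypothesis~\ref{h:3} always holds for large $p$, and for all $p>1$ if the most unstable mode is simple and depends continuously on $\eta$.

We call an initial datum $u_0\in W^{r,\infty}(\R)$ \emph{admissible} in each of the following three cases.
\begin{enumerate}
\item[(A)] \emph{Scalar equations, all data.} We have $n=1$, and either $m=1$, or $m=2$ and $\cP$ has real coefficients. The datum vanishes for $x>0$ and is not identically zero. Here Hypothesis~\ref{h:1} follows from $\Lambda(0)>0$ alone.
\item[(B)] \emph{Systems, step-like data.} Hypothesis~\ref{h:3} holds and $u_0$ vanishes for $x>0$. For some $\nu\ge r$ we have $|\partial_x^ju_0|\le C|x|^{\nu-j}$ for $j\le r$, and $|x|^{-\nu}u_0(x)\to v$ as $x\uparrow0$, with $e_\mathrm{ad}v\neq0$.
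\item[(C)] \emph{Systems, generic data.} We have $\eta_*<\eta_1<\sup_\Omega\Re z$ and $u_0\in Y\setminus E$. Here $Y$ is the Banach space with norm $\|(1+e^{\eta_1x})Ju_0\|_{L^\infty}$, and $E$ is the meager linear subspace defined in \eqref{e:E}, which depends only on $\cP$, $p$ and $\eta_1$.
\end{enumerate}

\paragraph{Main results.}
The first result does not require the solution to be bounded.

\begin{thm}[Lower bound]\label{t:lower}
There is $\eps_0>0$, depending only on $\cP$ and $N$, such that every solution of \eqref{e:pde} with admissible initial datum satisfies
\[
\limsup_{t\to\infty}\ \sup_{x\ge ct}|Ju(x,t)|\ge\eps_0\qquad\text{for all }c<\cl .
\]
\end{thm}

We measure the extent of the region invaded by time $t$ through
\[
X_\eps(t)=\sup\{x:\ |u(x,s)|\ge\eps\text{ for some }0<s\le t\}.
\]

\begin{thm}[Pushed or pulled]\label{t:dich}
Let $u$ be a bounded solution with admissible initial datum. There is a number $c_u\ge\cl$ such that one of the following holds for all sufficiently small $\eps>0$:
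\begin{itemize}
\item $u$ is pulled: $\lim_{t\to\infty}X_\eps(t)/t=c_u=\cl$;
\item $u$ is pushed: $\limsup_{t\to\infty}X_\eps(t)/t=c_u>\cl$.
\end{itemize}
In both cases, for each $0<\eta<\eta_+(c_u)$ there are $t_j\to\infty$ and $x_j$ with $x_j/t_j\to c_u$ such that $u(x_j+\cdot,t_j+\cdot)$ converges locally uniformly to a bounded entire solution $q\not\equiv0$ with $|Jq(x,t)|\le Ce^{-\eta(x-c_ut)}$ on $\R^2$.
\end{thm}

\begin{corollary}\label{c:cgl}
Let $a,b\in\R$ be arbitrary. Every solution of the complex Ginzburg--Landau equation
\[
u_t=(1+\ri a)u_{xx}+u-(1+\ri b)|u|^2u
\]
whose initial datum is bounded, nonzero, and vanishes for $x>0$ satisfies $X_\eps(t)/t\to2\sqrt{1+a^2}$ for all small $\eps>0$.
\end{corollary}

The marginal stability conjecture says that marginally stable fronts are selected. We prove the converse as far as the leading edge is concerned. A \emph{coherent front} is a nonzero bounded entire solution $q(x-ct,t)$ such that $q(\xi,t)$ is $T$-periodic in $t$ and tends to $0$ uniformly as $\xi\to+\infty$. We say that $u$ \emph{converges} to it if there are $C^1$ functions $\sigma,\vartheta$ with $\sigma'\to c$ and $\vartheta'\to1$ such that, for every $\xi_0$,
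\[
\sup_{\xi\ge\xi_0}|u(\sigma(t)+\xi,t)-q(\xi,\vartheta(t))|\to0\qquad\text{as }t\to\infty .
\]
This allows for logarithmic corrections to position and phase.

\begin{thm}[Selected fronts]\label{t:sel}
Suppose that a solution as in Theorem~\ref{t:dich} converges to a coherent front with speed $c$. Then $c\ge\cl$, and $|Jq(\xi,t)|\le C_\eta e^{-\eta\xi}$ for all $0<\eta<\eta_+(c)$. If $c=\cl$ and Hypothesis~\ref{h:2} holds, then there are $\alpha_l,\beta_l\in\C$ and $\delta>0$ such that, as $\xi\to\infty$,
\begin{equation}\label{e:tail}
q(\xi,t)=\sum_{l:\ \omega_lT\in2\pi\mathbb Z}e^{\ri\omega_lt-z_l\xi}\Big[\alpha_l\big(\xi e_l(z_l)-e_l'(z_l)\big)+\beta_le_l(z_l)\Big]+O\big(e^{-(\eta_*+\delta)\xi}\big).
\end{equation}
\end{thm}

A selected front therefore either decays strictly faster than $e^{-\eta_*\xi}$, as pushed fronts do, or it has the linear speed, a double root tail, and a period in resonance with a linear frequency $\omega_l$.

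\begin{thm}[Pushed-to-pulled transitions]\label{t:trans}
Fix $\cP$ satisfying Hypothesis~\ref{h:2}. Let $N_j\to N$ locally uniformly, with $|N_j(U)|\le C_0|U|^p$ for $|U|\le M$. Suppose that the equation with nonlinearity $N_j$ has a pushed solution $u_j$ with $|Ju_j|\le M$. Then the speeds $c_{u_j}$ are bounded, and for each of their limit points $c\geq\cl$ the equation with nonlinearity $N$ has a bounded entire solution $q\not\equiv0$ with
\begin{equation}\label{e:pure}
|q(x,t)|\le Ce^{-\eta_*(x-ct)}\qquad\text{on }\R^2 .
\end{equation}
\end{thm}

For a coherent front with $c=\cl$, the bound \eqref{e:pure} says that all $\alpha_l$ in \eqref{e:tail} vanish, which is the transition criterion of \cite{AHS}. If no solution satisfies \eqref{e:pure} with $c\geq\cl$, then for all nearby nonlinearities every solution with admissible datum and $|Ju|\le M$ is pulled.

\paragraph{Outline.}
Section~\ref{s:pre} collects linear facts. In Section~\ref{s:rates} we attach to the solution a holomorphic function $F$ on part of $\Sigma$, the asymptotic amplitude of each linear mode. Slow invasion would force $F$ to vanish near the double root. Analytic continuation carries this to steep modes, where it contradicts the form of the initial datum. For the Fisher--KPP equation, transforms of this kind were used by Berestycki, Brunet and Derrida \cite{BBD} and by Brunet \cite{Brunet}. This step yields only exponential growth rates. In Section~\ref{s:int} we convert them into amplitudes of order one by sliding a barrier onto $|Ju|$, as in the sliding method \cite{BN}, with a Fourier estimate in place of the maximum principle. Section~\ref{s:sel} proves Theorems~\ref{t:sel} and~\ref{t:trans}. Section~\ref{s:app} contains applications, and examples that explain the hypotheses.

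\section{Preliminaries}\label{s:pre}

\subsection{Linear estimates}

We write $\|f\|_\eta=\|e^{\eta x}f\|_{L^\infty}$ and $\hat f(z)=\int e^{zx}f(x)\,dx$, so that $\cP(\partial_x)$ transforms into $A(z)$. The letters $C$ and $\kappa$ denote positive constants that may change from line to line. If $\eta<\eta'<\eta''$ and $\eta'=\theta\eta+(1-\theta)\eta''$, then integrating the minimum of two exponentials gives
\begin{equation}\label{e:interp}
\|e^{\eta'x}f\|_{L^1}\le\Big(\frac1{\eta'-\eta}+\frac1{\eta''-\eta'}\Big)\|f\|_\eta^\theta\,\|f\|_{\eta''}^{1-\theta}.
\end{equation}
For $|k|\gg1+|\eta|$, the matrix $k^{-2m}A(\eta+\ri k)$ is close to $(-1)^mP_{2m}$. Hence there is $k_0\geq1$, of size $O(1+|\eta|)$, such that
\begin{equation}\label{e:high}
|e^{tA(\eta+\ri k)}|\le Ce^{-\kappa k^{2m}t}\qquad\text{for }|k|\ge k_0,\ t\geq0 .
\end{equation}
The same holds for $A(z)-cz$, locally uniformly in $c$. Since $P_{2m}$ is invertible, the eigenvalues $\mu$ of $A(z)-cz$ satisfy
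\begin{equation}\label{e:proper}
|z|^{2m}\le C(1+|\mu|).
\end{equation}
In particular, no branch $\mu(z)$ is constant. Let $G$ be the fundamental solution of $\partial_t-\cP(\partial_x)$.

\begin{lemma}\label{l:kernel}
For $\eta\ge0$, $\delta>0$ and $j<2m$,
\begin{equation}\label{e:kernel}
\|e^{\eta x}\partial_x^jG(\cdot,t)\|_{L^1}\le C(1+t^{-j/2m})e^{(\Lambda(\eta)+\delta)t},
\end{equation}
and the same bound holds after small changes of the coefficients of $\cP$. The function $\Lambda$ is convex, and $\Lambda(\eta)/\eta^{2m}\to\Lambda_0>0$ as $\eta\to\infty$.
\end{lemma}
\begin{proof}
For bounded $k$, Cauchy's formula gives $|e^{tA(\eta+\ri k)}|\le Ce^{(\Lambda(\eta)+\delta/2)t}$. This bound and \eqref{e:high} persist under perturbations. The transform of $\partial_x^jG$ is $(-z)^je^{tA(z)}$. We estimate it and its derivative in $L^2(dk)$, using $\partial_ze^{tA}=\int_0^te^{(t-s)A}A'e^{sA}ds$. Then \eqref{e:kernel} follows from $\|f\|_{L^1}^2\le C\|f\|_{L^2}\|xf\|_{L^2}$. Conversely, $\|e^{\eta x}G(\cdot,t)\|_{L^1}\ge e^{\Lambda(\eta)t}$. So $\Lambda$ is the limit of the convex functions $t^{-1}\log\|e^{\eta x}G(\cdot,t)\|_{L^1}$. By scaling, $\Lambda_0$ is the largest real part of an eigenvalue of $(1+\ri k)^{2m}P_{2m}$, $k\in\R$. It is positive: take $k=0$ if $m=1$, and note that $(1+\ri k)^{2m}$ takes every argument if $m\ge2$.
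\end{proof}

We also use two standard consequences of the Gaussian-type bounds on $G$ \cite{Eidelman}. First, $\int_1^\infty e^{\eta x}|\partial_x^jG(x,t)|dx$ is bounded for $0<t\le1$. Second, there are \emph{interior estimates}: bounds on $u$ and $u_t-\cP u$ in a cylinder give bounds on $\partial_x^ju$, $j<2m$, and on their H\"older norms, in any smaller cylinder.

\subsection{The nonresonant region}

\begin{lemma}\label{l:geom}
The function $\Lambda(\eta)/\eta$ is strictly increasing on $[\eta_*,\infty)$, and $\sup_\Omega\Re z\ge p\eta_*$. Hypothesis~\ref{h:3} holds if $p$ is sufficiently large. If the maximum in \eqref{e:Lambda} is attained along a continuous curve in $\Sigma$ parametrized by $\eta>\eta_*$, then this curve lies in $\Omega$ and Hypothesis~\ref{h:3} holds, for every $p>1$.
\end{lemma}
\begin{proof}
Let $(\lambda_*,z_*)$ be the simple maximizer in Hypothesis~\ref{h:1}, and put $\mu=\lambda-\cl z$. On the branch through this point, $\Re\mu(z_*)=0$ and $\Re\mu(z)\le\Lambda(\Re z)-\cl\Re z=o(|z-z_*|)$. Thus $\mu-\mu(z_*)$ vanishes at $z_*$ to a finite order that is at least two. It follows that $\Re\mu>0$ on a short segment from $z_*$ into $\{\Re z>\eta_*\}$. Hence $\Lambda(\eta)>\cl\eta$ just to the right of $\eta_*$, and convexity gives the monotonicity.

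Consider the irreducible component of $\{\det(A(z)-\lambda)=0\}$ through $(\lambda_*,z_*)$. Only finitely many of its points lie outside $\Sigma$ or are critical for $\mu$, and $\mu$ is proper on it by \eqref{e:proper}. Move slightly off the segment to a point whose value $\mu_0$, with $\Re\mu_0>0$, is such that the ray $\mu_0+[0,\infty)$ misses the finitely many exceptional values. The ray lifts to a path in $\Sigma$. Write $\eta=\Re z$ along it. Since $0<\Re\mu\le\Lambda(\eta)-\cl\eta$, we have $\eta>\eta_*$ throughout and $\eta\to\infty$. While $\eta\le p\eta_*$, the inequality defining $\cR$ reads $\Re\mu>0$, so the path reaches $\eta=p\eta_*$ within $\Omega$. Moreover $\Re\mu\ge\kappa\eta^{2m}$ on the path by \eqref{e:proper}, whereas $p\bar\Lambda(\eta/p)-\cl\eta\le Cp^{1-2m}\eta^{2m}$. This proves Hypothesis~\ref{h:3} for large $p$.

Finally, monotonicity gives $\Lambda(\eta)>p\bar\Lambda(\eta/p)$ for $\eta>\eta_*$, and the ratio of the two sides tends to $p^{2m-1}>1$.
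\end{proof}

\begin{lemma}\label{l:scalar}
In case (A), $\Lambda$ is differentiable. For $\eta>\eta_*$ and $b\in\R$, every component of $\{k:\Re A(\eta+\ri k)>b\}$ contains a $k$ such that $(A(z),z)\in\Omega$ for $z=\eta+\ri k$.
\end{lemma}
\begin{proof}
The function $\Re A(\eta+\ri k)$ is a strictly concave quadratic in $k$ if $m=1$, and in $k^2$ if $m=2$. Its maximizer $k(\eta)$ is therefore continuous and unique, up to sign if $m=2$. This makes $\Lambda$ differentiable. Every component of a superlevel set contains a maximizer, and the maximizers lie in $\Omega$ by Lemma~\ref{l:geom}.
\end{proof}

We now define the exceptional set in (C). Fix a path in $\cR$ that starts from the line $\Re z=\eta_*$, and follow it to its first point $(\lambda^1,z^1)$ with $\Re z^1=\eta_1$. Write $\Pi(z)$ for the projection on the branch through this point, fix $a_0>0$ small, and set
\begin{equation}\label{e:E}
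E=\Big\{u_0\in Y:\ \sup_{0<a<a_0}|\Pi(z^1-a)\,\hat u_0(z^1-a)|<\infty\Big\}.
\end{equation}
This is a linear subspace and a countable union of closed sets. It is proper. Indeed, if $u_0(x)$ equals $e^{-z^1x}$ times the eigenvector for large $x$, then $\Pi\hat u_0$ has a pole at $z^1$; for real systems take the real or the imaginary part of this datum. A proper subspace has empty interior, so $E$ is meager.

\subsection{Unique continuation}

The next lemma is needed only in case (A). It rests on a smoothing estimate that is uniform in the exponential weight, an approach familiar from dispersive equations \cite{KPV}.

\begin{lemma}\label{l:uc}
Let $\cQ$ be a scalar polynomial of degree $2m$ and let $V\in L^1(a,\infty)$. Suppose that $w$ satisfies
\[
|w_t-\cQ(\partial_\xi)w|\le V(\xi)\sum_{j<2m}|\partial_\xi^jw|\qquad\text{on }(a,\infty)\times\R,
\]
and that $\sup_{\xi>a}e^{\eta\xi}\|\partial_\xi^jw(\xi,\cdot)\|_{L^2(\R)}<\infty$ for all $\eta>0$ and $j<2m$. Then $w\equiv0$.
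\end{lemma}
\begin{proof}
Let $W=\chi(\xi)w$, where the smooth cutoff $\chi$ vanishes near $a$ and equals $1$ for large $\xi$. Put $f=W_t-\cQ(\partial_\xi)W$. We claim that
\begin{equation}\label{e:carl}
\sup_\xi e^{\eta\xi}\sum_{j<2m}\|\partial^j_\xi W(\xi,\cdot)\|_{L^2}\le C_1\int e^{\eta\xi}\|f(\xi,\cdot)\|_{L^2}\,d\xi
\end{equation}
for all large $\eta$, with $C_1$ depending only on $\cQ$.

Denote the Fourier transform in $t$ by a tilde, and fix a frequency $\omega$ outside a null set. Let $\zeta_1,\dots,\zeta_{2m}$ be the roots of $\ri\omega-\cQ$, and let $W_i$ result from applying the polynomial $(\ri\omega-\cQ(\zeta))/(\zeta-\zeta_i)$ in $\zeta=\partial_\xi$ to $\tilde W$. Then $(\partial_\xi-\zeta_i)W_i=\tilde f$ and $e^{\eta\xi}W_i\in W^{1,1}(\R)$. Integrating from $-\infty$ if $\eta+\Re\zeta_i\le0$, and from $+\infty$ otherwise, we find $\|W_i\|_\eta\le\|e^{\eta\xi}\tilde f\|_{L^1}$. Now $\sum_iW_i=-\cQ'(\partial_\xi)\tilde W$, and $\cQ'$ does not depend on $\omega$. If $\zeta'$ is a root of $\cQ'$ and $\eta\ge1+|\zeta'|$, then integration from $+\infty$ gives $\|\phi\|_\eta\le\|(\partial_\xi-\zeta')\phi\|_\eta$ whenever $e^{\eta\xi}\phi\in W^{1,1}$. Removing the $2m-1$ factors of $\cQ'$ one at a time, we obtain $\sum_{j<2m}\|\partial_\xi^j\tilde W\|_\eta\le C\|e^{\eta\xi}\tilde f\|_{L^1}$. Plancherel's theorem and Minkowski's inequality give \eqref{e:carl}.

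Let $b\in[a,\infty]$ be minimal such that $w=0$ for $\xi>b$, and suppose $b>a$. Choose $b'\in(a,b)$ with $C_1\int_{b'}^bV\le\frac12$, and take $\chi=1$ on $[b',\infty)$. The contribution of $\xi>b'$ to the right side of \eqref{e:carl} is absorbed by the left side, and the rest is at most $Ce^{\eta b'}$. Letting $\eta\to\infty$ gives $w=0$ for $\xi>b'$, a contradiction.
\end{proof}

\section{Growth rates in the leading edge}\label{s:rates}

In order to treat unbounded solutions, we allow the wake to be cut off. Fix $0\le c_0<\cl$ and put $S=\{t\ge1,\ x\le c_0t\}$. A \emph{truncated solution} is a mild solution $u$ of $u_t=\cP u+h$ that agrees outside $S$ with a solution $u^\circ$ of \eqref{e:pde}, and for which $Ju$ and $h$ are bounded on $\R\times[0,\infty)$. Then
\begin{equation}\label{e:h}
|h|\le C|Ju|^p+C\mathbf 1_S .
\end{equation}
A bounded solution is a truncated solution with $c_0=0$. In this section and the next, $u$ is a truncated solution with admissible initial datum, and $M>\limsup_{t\to\infty}(\|Ju(t)\|_0+\|h(t)\|_0)$. We set $\eta_1=\infty$ in cases (A) and (B).

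\subsection{The speed of a solution}

For $0<\eta<\eta_1$ define
\[
H(\eta,t)=\log\|Ju(t)\|_\eta,\qquad g(\eta)=\max\Big\{c_0\eta,\ \limsup_{t\to\infty}\frac{H(\eta,t)}t\Big\}.
\]
We have $|h|\le C|Ju|+C\mathbf 1_S$. Duhamel's formula, \eqref{e:kernel} and Gronwall's inequality, applied first with the bounded weights $\min\{e^{\eta x},R\}$, therefore give $H(\eta,t)\le C(1+t)$. Starting this estimate at a late time shows that $g(\eta_*)$ is bounded in terms of $M$ and the equation.

The function $H$ is convex in $\eta$, and $H(\theta\eta,t)\le\theta H(\eta,t)+C$ for $0<\theta<1$ because $Ju$ is bounded. So $g$ is convex and continuous, and $g(\eta)/\eta$ is nondecreasing. We define
\[
c_u=\lim_{\eta\downarrow0}g(\eta)/\eta .
\]
By \eqref{e:h} and \eqref{e:interp}, for each $\delta>0$ and locally uniformly in $0<\eta<p\eta_1$,
\begin{equation}\label{e:hrate}
\|e^{\eta x}h(t)\|_{L^1\cap L^\infty}\le Ce^{(p\,g(\eta/p)+\delta)t}.
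\end{equation}

\begin{lemma}\label{l:rates}
If $g(\eta)>c_u\eta$, then $p\,g(\eta/p)<g(\eta)\le\Lambda(\eta)$. Consequently, on $(0,\eta_1)$:
\begin{itemize}
\item if $c_u\ge\cl$, then $g(\eta)=c_u\eta$ for $\eta\le\eta_+(c_u)$;
\item if $c_u\le\cl$, then $g\le\bar\Lambda$.
\end{itemize}
\end{lemma}
\begin{proof}
If $p\,g(\eta/p)=g(\eta)$, then $g(\eta')/\eta'$ is constant on $[\eta/p,\eta]$. By convexity and monotonicity it is then constant on $(0,\eta]$, so $g(\eta)=c_u\eta$. This proves the strict inequality. Duhamel's formula with \eqref{e:kernel} and \eqref{e:hrate} gives $g(\eta)\le\max\{\Lambda(\eta),p\,g(\eta/p)\}$, which proves the other one. Thus $g(\eta)\le\max\{c_u\eta,\Lambda(\eta)\}$ for all $\eta$. The two consequences follow from this for $\eta\ge\eta_*$, and from monotonicity of $g(\eta)/\eta$ for $\eta\le\eta_*$.
\end{proof}

\subsection{Asymptotic amplitudes}

The transform of $u$ satisfies $\partial_t\hat u=A(z)\hat u+\hat h$. By \eqref{e:hrate}, the limit
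\begin{equation}\label{e:F}
F(\lambda,z):=\lim_{t\to\infty}e^{-\lambda t}\,\Pi(\lambda,z)\hat u(z,t)=\Pi(\lambda,z)\Big(\hat u_0(z)+\int_0^\infty e^{-\lambda t}\hat h(z,t)\,dt\Big)
\end{equation}
exists and is holomorphic on the open set
\[
\mathcal D=\{(\lambda,z)\in\Sigma:\ 0<\Re z<\eta_1,\ \Re\lambda>p\,g(\Re z/p)\}.
\]
If $c_u\le\cl$, then $\mathcal D$ contains $\cR\cap\{\Re z<\eta_1\}$ by Lemma~\ref{l:rates}.

\begin{prop}\label{p:nonzero}
If $c_u\le\cl$, then $F\ne0$ at points of $\cR$ with $\Re z$ arbitrarily close to $\eta_*$.
\end{prop}
\begin{proof}
Suppose not. By the identity theorem, $F$ vanishes on every component of $\cR\cap\{\Re z<\eta_1\}$ that reaches the line $\Re z=\eta_*$. In cases (A) and (B) this gives $F\equiv0$ on $\Omega$.

\emph{Case (C).} Here $F=0$ on a half-disc to the left of $(\lambda^1,z^1)$. The integral in \eqref{e:F} is bounded on a full disc, since \eqref{e:hrate} holds up to $p\eta_1$ and $(\lambda^1,z^1)\in\cR$. Hence $u_0\in E$, a contradiction.

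\emph{Case (B).} Fix $\delta>0$ small and let $\eta$ be large. The function $U(y,s)=u(y/\eta,s/\eta^{2m})$ solves a parabolic system whose linear part tends to $P_{2m}\partial_y^{2m}$ as $\eta\to\infty$. Since $r<2m$, its forcing term $\eta^{-2m}h$ is bounded by $C\eta^{-1}|JU|+C\mathbf 1_S$. We have $|e^yJU(y,0)|\le C\eta^{-\nu}$. Also $e^y\mathbf 1_S\le\eta^{-\nu}e^{\delta s}$, because $t\geq1$ on $S$. Lemma~\ref{l:kernel} and Gronwall's inequality give $|e^yJU(y,s)|\le C\eta^{-\nu}e^{(\Lambda_0+\delta)s}$, with $C$ independent of large $\eta$. Thus
\[
\|Ju(t)\|_\eta\le C\eta^{r-\nu}e^{(\Lambda_0+\delta)\eta^{2m}t}.
\]
We apply this with $(1\pm\delta)\eta/p$ in place of $\eta$, and use \eqref{e:h}, \eqref{e:interp} and $\nu\ge r$. For $\Re z=\eta$ we obtain
\[
|\hat h(z,t)|\le C\eta^{r-\nu-1}\exp\big((p^{1-2m}\Lambda_0+O(\delta))\eta^{2m}t\big).
\]
Note that $p\Lambda(\eta/p)\sim p^{1-2m}\Lambda_0\eta^{2m}$. Along the sequence of Hypothesis~\ref{h:3}, and for $\delta$ small, the integral in \eqref{e:F} is therefore $O(\eta^{r-2m-\nu-1})=o(\eta^{-\nu-1})$. On the other hand, $|z|\le C\eta$ along this sequence by \eqref{e:high}, and $\hat u_0(z)=\Gamma(\nu+1)z^{-\nu-1}v+o(\eta^{-\nu-1})$. Multiply \eqref{e:F} by $z^{\nu+1}$ and by the unit left eigenvector. In the limit we find $e_\mathrm{ad}v=0$, a contradiction.

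\emph{Case (A).} We first show that $g(\eta)\le\cl\eta$ for all $\eta>0$. If this fails at $\eta$, then $\eta>\eta_*$, and Lemma~\ref{l:rates} allows us to choose $b$ with $p\,g(\eta/p)<b<g(\eta)$. On the line $\Re z=\eta$, each component of $\{\Re A(z)>b\}$ lies in $\mathcal D$ and meets the open set $\Omega$ by Lemma~\ref{l:scalar}. Hence $F=0$ on it, which means that
\[
\hat u(z,t)=-\int_t^\infty e^{A(z)(t-s)}\hat h(z,s)\,ds .
\]
Where $\Re A(z)\le b$ we use the usual Duhamel formula. In both formulas $|e^{A(z)(t-s)}|\le e^{b(t-s)}$, so Plancherel's theorem and \eqref{e:hrate} give
\[
\|e^{\eta x}u(t)\|_{L^2}\le e^{bt}\|e^{\eta x}u_0\|_{L^2}+\int_0^\infty e^{b(t-s)}\|e^{\eta x}h(s)\|_{L^2}\,ds\le Ce^{bt}.
\]
Since $e^{\eta x}\partial_x^jG(\cdot,1)\in L^2$, Duhamel's formula on $[t,t+1]$ yields $\|Ju(t+1)\|_\eta\le Ce^{bt}$. This contradicts $g(\eta)>\max\{b,c_0\eta\}$.

Next, put $c=\cl+1$. For $\xi>1$ let $w(\xi,t)=u(\xi+ct,t)$ if $t>0$, and $w=0$ if $t\le0$. We have just shown that $Jw$ decays faster than any exponential in $\xi$, uniformly in $t$. As $u_0$ vanishes for $x>0$, it follows that $|w_t-\cP w-cw_\xi|\le Ce^{-\xi}|Jw|$ on $(1,\infty)\times\R$. Moreover $e^{\eta\xi}|\partial_\xi^jw|\le C_\eta e^{-\eta t/2}$ for all $\eta>0$ and $j<2m$. For $t\ge1$ this follows from Duhamel's formula on $[t-1,t]$. For $t\le1$ it follows from the bound on $G$ in $x\ge1$ noted after Lemma~\ref{l:kernel}. Lemma~\ref{l:uc} now shows that $u^\circ=u=0$ for $x>ct+1$.

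Finally, take any $x_1\in\R$ and $t_1>0$, and let $y(t)=x_1-1+B(t-t_1)^2$. Choose $B$ so large that $y(t)>ct+1$ for all $t\ge0$ with $|t-t_1|\ge t_1/2$. On $\xi>0$, the function $u^\circ(\xi+y(t),t)$ then has bounded support, contained in $|t-t_1|\le t_1/2$. Its extension by zero satisfies the assumptions of Lemma~\ref{l:uc} with $\cQ=\cP$ and with $V$ bounded and of bounded support; the term $y'(t)\partial_\xi$ is counted as an error. So $u^\circ(x_1,t_1)=0$. Hence $u_0\equiv0$, a contradiction.
\end{proof}

\begin{prop}\label{p:rate}
We have $c_u\ge\cl$. If $c_u=\cl$, then $H(\eta,t)/t\to\cl\eta$ as $t\to\infty$, for all $0<\eta<\eta_*$.
\end{prop}
\begin{proof}
Assume $c_u\le\cl$, and let $\eta<\eta_*<\eta''<\eta_1$. Choose $(\lambda,z)\in\cR$ with $F(\lambda,z)\ne0$ and $\eta':=\Re z<\eta''$. Since $\Re\lambda>\cl\eta'$, formula \eqref{e:F} gives $\|e^{\eta'x}u(t)\|_{L^1}\ge e^{\cl\eta't}$ for all large $t$. By \eqref{e:interp} and $g(\eta'')\le\Lambda(\eta'')$,
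\[
\liminf_{t\to\infty}\frac{H(\eta,t)}t-\cl\eta\ \ge\ -(\eta'-\eta)\,\frac{\Lambda(\eta'')-\cl\eta''}{\eta''-\eta'} .
\]
Let $\eta'\downarrow\eta_*$, as Proposition~\ref{p:nonzero} permits, and then $\eta''\downarrow\eta_*$. The right side tends to $0$ because $\Lambda'(\eta_*)=\cl$. Together with $g\le\bar\Lambda$, this proves both claims.
\end{proof}

\section{From the leading edge to the interface}\label{s:int}

Growth rates do not show that $u$ is ever of order one near $x=c_ut$. We will touch $|Ju|$ from above with a barrier whose logarithm is slightly concave. A contact far out in the tail would produce a linear wave packet that stays localized and keeps its size for too long. This is ruled out when neutral modes cross the imaginary axis transversally.

\subsection{No contact in the tail}

\begin{lemma}\label{l:trans}
Let $c\in\R$ and let $I\subset(0,\infty)$ be an open interval. There are $\gamma_-<\gamma_+$ in $I$ and $s_0,C>0$ with the following property. For $\gamma\in[\gamma_-,\gamma_+]$ and $|c'-c|\le s_0$, let $d(k)$ be the distance from the spectrum of $A(z)-c'z$, $z=\gamma+\ri k$, to the imaginary axis. Then $\{k:d(k)\le\delta\}$ has measure at most $C\delta$, for all $\delta>0$.
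\end{lemma}
\begin{proof}
Away from finitely many points $z$, the distinct eigenvalues of $A(z)-cz$ are locally holomorphic functions $\mu_i$ with $\mu_i'\ne0$. The sets $\{\Re\mu_i=0\}$ form countably many smooth arcs. By Sard's theorem there is $\gamma_0\in I$ such that the line $\Re z=\gamma_0$ misses the exceptional points and is transverse to all arcs. Thus $\partial_k\Re\mu_i\ne0$ at each zero of $\Re\mu_i$ on this line. By \eqref{e:high} there are finitely many zeros. For $\gamma$ near $\gamma_0$, $|\partial_k\Re\mu_i|$ is bounded below near these zeros, and $|\Re\mu_i|\ge\kappa(1+k^{2m})$ elsewhere. Changing $c$ to $c'$ shifts all real parts by the small constant $(c-c')\gamma$. The claim follows.
\end{proof}

For $B\in(0,\infty]$, let $\psi_B$ be the convex $C^1$ function with $\psi_B(\zeta)=\gamma_-\zeta$ for $\zeta\le0$ and
\[
\psi_B''(\zeta)=\tfrac15(\gamma_+-\gamma_-)\big[(1+\zeta)^{-5/4}+B^{-1}\mathbf 1_{\{\zeta<B\}}\big]\qquad\text{for }\zeta>0 .
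\]
Then $\gamma_-\le\psi_B'\le\gamma_+$.

\begin{lemma}\label{l:contact}
In the setting of Lemma~\ref{l:trans}, for each $M_1$ there are $L$ and $Z$ with the following property. Let $\zeta\le B/2$ and $|c'-c|\le s_0$. Let $w$ be a bounded mild solution of $w_\tau=\cP(\partial_\xi)w+c'w_\xi+h$ for $|\tau|\le L\sqrt B$, with
\[
|Jw|\le M_1e^{-\psi_B(\zeta+\xi)},\qquad |h|\le M_1\min\{1,e^{-p\psi_B(\zeta+\xi)}\},\qquad |Jw(0,0)|\ge M_1^{-1}e^{-\psi_B(\zeta)} .
\]
Then $\zeta\le Z$.
\end{lemma}
\begin{proof}
Let $L\geq1$ and let $\zeta$ be large. The constants $C,\kappa$ below do not depend on $L$, $B$ or $\zeta$. Write $\psi=\psi_B$ and $\gamma=\psi'(\zeta)$, and define $R$ by $R^{-2}=\zeta^{-5/4}+B^{-1}$. Then $\sqrt{\zeta/2}\le R\le\min\{\zeta^{5/8},\sqrt B\}$. We have $\psi''\ge\kappa R^{-2}$ on $[\zeta/2,3\zeta/2]$, so by convexity
\[
\phi(\xi):=\psi(\zeta+\xi)-\psi(\zeta)-\gamma\xi\ge\kappa R^{-2}\min\{\xi^2,\zeta|\xi|\}.
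\]
Put $W=e^{\psi(\zeta)}w$ and $f=e^{\psi(\zeta)}h$. Both $e^{\gamma\xi}|JW|$ and $e^{\gamma\xi}|f|$ are at most $M_1e^{-\phi}$. For $\xi\ge-\zeta/2$, the bound on $f$ gains a factor $e^{-(p-1)\gamma_-\zeta/2}$. For $\xi\le-\zeta/2$ we have $\phi\ge\kappa\zeta^{3/4}$. Since $\zeta^{3/4}\ge R^{6/5}$, we conclude that
\begin{equation}\label{e:packet}
\|e^{\gamma\xi}JW(\tau)\|_{L^1}\le CR,\qquad\|e^{\gamma\xi}f(\tau)\|_{L^1\cap L^2}\le Ce^{-\kappa R^{6/5}}\qquad\text{for }|\tau|\le LR .
\end{equation}
For $z=\gamma+\ri k$ we have $\partial_\tau\hat W=\cA\hat W+\hat f$, where $\cA=A(z)-c'z$.

\emph{High frequencies.} For $|k|\ge k_0$ we use Duhamel's formula on $[-R,0]$. By \eqref{e:high}, \eqref{e:packet}, the Cauchy--Schwarz inequality and Plancherel's theorem,
\[
\int_{|k|\ge k_0}|k|^r|\hat W(z,0)|\,dk\le CRe^{-\kappa R}+Ce^{-\kappa R^{6/5}}\int_0^Rs^{-(2r+1)/4m}\,ds .
\]
As $2r+1<4m$, this tends to $0$ as $R\to\infty$.

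\emph{Low frequencies.} For $|k|\le k_0$ the matrix $\cA$ is bounded. If $\zeta$ is large enough depending on $L$, then \eqref{e:packet} gives
\[
|e^{\tau\cA}\hat W(z,0)|\le|\hat W(z,\tau)|+CLR\,e^{CLR-\kappa R^{6/5}}\le CR\qquad\text{for }|\tau|\le LR .
\]
Let $\mu_1,\dots,\mu_n$ be the eigenvalues of $\cA$, choose signs $\epsilon_i$ with $\epsilon_i\Re\mu_i=|\Re\mu_i|$, and put $\tau_1=LR/n$. By the Cayley--Hamilton theorem,
\[
\prod_{i=1}^n\big(I-e^{-\epsilon_i\tau_1\mu_i}e^{\epsilon_i\tau_1\cA}\big)=0 .
\]
Expanding the product writes $I$ as a sum of $2^n-1$ matrices $e^{\tau\cA}$ with $|\tau|\le LR$, with coefficients of modulus at most $e^{-\tau_1d(k)}$. Hence $|\hat W(z,0)|\le CRe^{-\tau_1d(k)}$. By Lemma~\ref{l:trans},
\[
\int_{|k|\le k_0}|\hat W(z,0)|\,dk\le CR/\tau_1\le C/L .
\]

Fourier inversion now gives $M_1^{-1}\le|JW(0,0)|\le C/L+o(1)$ as $\zeta\to\infty$. We fix $L>2CM_1$ and obtain a bound on $\zeta$.
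\end{proof}

\subsection{Locating the interface}

\begin{prop}\label{p:slide}
Let $c>c_0$ and $0<\eta<\eta_2<\eta_1$. Suppose that $g(\eta_2)\le c\eta_2$, and that $H(\eta,T_j)/T_j\to c\eta$ for a sequence $T_j\to\infty$. Then there are points $(x_j,t_j)$ with $t_j/T_j\to1$ and $x_j/T_j\to c$ such that, for large $j$,
\begin{equation}\label{e:slide}
|Ju(x_j,t_j)|\ge\eps_1,\qquad|Ju(x_j+x,t_j+t)|\le Me^{-\eta(x-ct)+o(1)} .
\end{equation}
Here $o(1)\to0$ as $j\to\infty$, uniformly for $x\in\R$ and bounded $t$. The constant $\eps_1>0$ depends only on the equation, $M$, $\eta$, $\eta_2$, and an upper bound for $c$.
\end{prop}
\begin{proof}
Apply Lemma~\ref{l:trans} with $I=(\eta,\eta_2)$. Write $T=T_j$ and $\tilde u(\xi,t)=u(\xi+ct,t)$. By assumption there are $\rho=\rho_j\to\infty$ with $\rho=o(T)$, and points $\xi_*$, such that
\begin{equation}\label{e:apriori}
|J\tilde u|\le M\min\{1,e^{-\eta_2(\xi-\rho)}\}\ \text{ for }t\in[T/2,2T],\qquad|J\tilde u(\xi_*,T)|\ge Me^{-\eta(\xi_*+\rho)} .
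\end{equation}
These inequalities force $\xi_*=O(\rho)$. Take $B=\sqrt{\rho T}$ and $\psi=\psi_B$, and define
\begin{equation}\label{e:y}
y=\sup\Big\{\xi-\frac{(t-T)^2}T-\psi^{-1}\Big(\log\frac M{|J\tilde u(\xi,t)|}\Big):\ \xi\in\R,\ t\in[T/2,2T]\Big\}.
\end{equation}
Thus $y$ is the smallest shift for which $|J\tilde u|\le M\exp\big(-\psi(\xi-y-(t-T)^2/T)\big)$ on this strip. Since $\gamma_+<\eta_2$, the expression in \eqref{e:y} tends to $-\infty$ as $|\xi|\to\infty$. So the supremum is attained, say at $(\xi_0,t_0)$. Evaluating at $(\xi_*,T)$ shows $y\ge-C\rho$.

Put $\zeta=\xi_0-y-(t_0-T)^2/T$, so that $|J\tilde u(\xi_0,t_0)|=Me^{-\psi(\zeta)}$. By \eqref{e:apriori} we have $\zeta\ge0$ and $\gamma_+\zeta\ge\psi(\zeta)\ge\eta_2(\xi_0-\rho)$, that is,
\[
(\eta_2-\gamma_+)\zeta+\eta_2\frac{(t_0-T)^2}T+\eta_2y\le\eta_2\rho .
\]
Hence $\zeta$, $(t_0-T)^2/T$, $y$ and $\xi_0$ are all $O(\rho)$. In particular $\zeta\le B/2$ for large $j$, and $s:=2(t_0-T)/T\to0$.

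The function $w(\xi,\tau)=\tilde u(\xi_0+\xi+s\tau,t_0+\tau)$ solves the equation in the frame with speed $c'=c+s$, and
\begin{equation}\label{e:wbound}
|Jw(\xi,\tau)|\le M\min\{1,e^{-\psi(\zeta+\xi-\tau^2/T)}\}.
\end{equation}
For any fixed $L$ we have $\tau^2/T\to0$ uniformly on $|\tau|\le L\sqrt B$. For these times the set $S$ lies in $\{\zeta+\xi<0\}$, because $c>c_0$. For large $j$, the assumptions of Lemma~\ref{l:contact} therefore hold with a constant $M_1$ that depends only on $M$ and $N$. We conclude that $\zeta\le Z$.

Now \eqref{e:slide} holds with $t_j=t_0$, $x_j=\xi_0+ct_0$ and $\eps_1=Me^{-\gamma_+Z}$. Its second part follows from \eqref{e:wbound}, since $\zeta\geq0$ and $\gamma_->\eta$. Finally, a compact range of speeds is covered by finitely many of the intervals $|c'-c|<s_0/2$, which gives the stated dependence of $\eps_1$.
\end{proof}

In the pushed case, the decay of a limit improves by itself.

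\begin{lemma}\label{l:boot}
Let $c>\cl$, and let $q$ be a bounded entire solution with $|Jq|\le Ce^{-\eta(x-ct)}$ for $\eta=\eta_*$. Then
\begin{equation}\label{e:entire}
q(t)=\int_0^\infty G(s)*N(Jq(t-s))\,ds,
\end{equation}
and a bound of the same form holds for all $0<\eta<\eta_+(c)$.
\end{lemma}
\begin{proof}
Since $\Lambda(\eta_*)<c\eta_*$, we have $\|G(s)*q(t-s)\|_{\eta_*}\to0$ as $s\to\infty$. This gives \eqref{e:entire}. If the bound holds with exponent $\eta$, then $N(Jq)$ satisfies it with every exponent $\eta'\in[0,p\eta]$. If also $\eta_*\le\eta'<\eta_+(c)$, then $\Lambda(\eta')<c\eta'$, so \eqref{e:entire} and \eqref{e:kernel} give the bound for $Jq$ with exponent $\eta'$. Iterate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dich}]
Take $c_0=0$. By Proposition~\ref{p:rate} and Lemma~\ref{l:rates}, $c_u\ge\cl$ and $g(\eta)=c_u\eta$ for $\eta<\min\{\eta_1,\eta_+(c_u)\}$. This implies $\limsup X_\eps(t)/t\le c_u$. It also shows that Proposition~\ref{p:slide} applies with $c=c_u$, any $\eta<\eta_2$ in this range, and a suitable sequence $T_j$.

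By interior estimates, the translates $u(x_j+\cdot,t_j+\cdot)$ are locally precompact together with their $x$-derivatives up to order $r$. By \eqref{e:slide}, every limit is a nonzero entire solution with the required decay. If $c_u>\cl$, we take $\eta=\eta_*$ and use Lemma~\ref{l:boot} to reach all exponents below $\eta_+(c_u)$. Compactness and \eqref{e:slide} also give $\eps_2>0$ with $\sup_{|x-x_j|\le1}|u(x,t_j)|\ge\eps_2$. So $X_\eps(t_j)\ge x_j-1$ for $\eps\le\eps_2$, and $\limsup X_\eps(t)/t=c_u$.

If $c_u=\cl$, Proposition~\ref{p:rate} allows the choice $T_j=j$. Since $X_\eps$ is nondecreasing and $t_j/j\to1$, we obtain $\liminf X_\eps(t)/t\ge\cl$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
Denote the solution by $u^\circ$. We may assume that $0\le c<\cl$, and that $|Ju^\circ|\le1$ for $x\ge ct$ and large $t$, since otherwise the upper limit is at least $1$. Fix $c_0\in(c,\cl)$ and a smooth $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. For large $t_1$, set
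\[
u(x,t)=\big(1-\chi(t-t_1)\chi(c_0t-x)\big)u^\circ(x,t).
\]
For $t\ge t_1+1$ this function is supported in $x\ge c_0t-1$. By interior estimates, $u$ is a truncated solution, and $M$ can be chosen to depend only on the equation. By Proposition~\ref{p:rate}, $\cl\le c_u\le g(\eta_*)/\eta_*$, and the right side is bounded in terms of the equation. By Lemma~\ref{l:rates} we may apply Proposition~\ref{p:slide} with speed $c_u$, $\eta=\eta_*/2$ and $\eta_2=\eta_*$. It gives points with $x_j/t_j\to c_u>c_0$ at which $|Ju^\circ|=|Ju|\ge\eps_1$, where $\eps_1$ depends only on the equation. Take $\eps_0=\min\{1,\eps_1\}$.
\end{proof}

\section{Selected fronts and the transition}\label{s:sel}

\subsection{Tails of selected fronts}

\begin{proof}[Proof of Theorem~\ref{t:sel}]
Convergence to the front implies $c\le\limsup X_\eps(t)/t\le\max\{c,0\}$ for small $\eps$. Since $c_u\ge\cl>0$, we get $c=c_u$.

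Let $\eta<\min\{\eta_1,\eta_+(c)\}$ and take $(x_j,t_j)$ as in \eqref{e:slide}. The differences $x_j-\sigma(t_j)$ are bounded above, since otherwise a subsequence of the translates $u(x_j+\cdot,t_j+\cdot)$ would tend to zero. Hence $|Ju(\sigma(t_j+t)+\xi,t_j+t)|\le Ce^{-\eta\xi}$ for $t\in[0,T]$ and large $j$. Passing to a subsequence along which $\vartheta(t_j)$ converges modulo $T$, we obtain $|Jq|\le Ce^{-\eta\xi}$. If $c>\cl$, Lemma~\ref{l:boot} extends this to all $\eta<\eta_+(c)$.

Now let $c=\cl$, $\cA(z)=A(z)-cz$ and $h=N(Jq)$. By periodicity,
\[
\big(I-e^{T\cA(z)}\big)\hat q(z,t)=\int_0^Te^{s\cA(z)}\hat h(z,t-s)\,ds\qquad\text{for }0<\Re z<\eta_* .
\]
The right side is holomorphic for $0<\Re z<p\eta_*$. By \eqref{e:high} it is $O(|z|^{-2m})$ as $|z|\to\infty$ in closed substrips, while $e^{T\cA(z)}\to0$. So $\hat q$ extends meromorphically to a strip $|\Re z-\eta_*|\le\delta$. For small $\delta$ its only poles are at the points $z_l$ with $\omega_lT\in2\pi\mathbb Z$. There, only the components along the corresponding $e_l(z)$ are singular, with poles of order at most two by Hypothesis~\ref{h:2}. Up to a holomorphic term, such a component at time $t$ equals its value at time $0$ multiplied by $e^{(\lambda_l(z)-cz)t}=e^{\ri\omega_lt}(1+O(|z-z_l|^2))$. Its principal part is therefore proportional to $e^{\ri\omega_lt}$. We shift the contour in $q(\xi,t)=\frac1{2\pi\ri}\int e^{-z\xi}\hat q(z,t)\,dz$ from $\Re z=\eta_*-\delta$ to $\Re z=\eta_*+\delta$. The residues give \eqref{e:tail}.
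\end{proof}

\subsection{Limits of pushed solutions}

\begin{proof}[Proof of Theorem~\ref{t:trans}]
The speeds $c_j=c_{u_j}$ are bounded by the Gronwall estimate on $g(\eta_*)$ in Section~\ref{s:rates}. Assume $c_j\to c$. Theorem~\ref{t:dich} gives nonzero entire solutions, which we write as $q_j(\xi,t)$ with $\xi=x-c_jt$. They satisfy $|Jq_j|\le\min\{M,C_je^{-\eta_*\xi}\}$. We need to translate them so that the limit is nonzero and the constant in the exponential bound is uniform.

\emph{Normalization.} Apply Lemma~\ref{l:trans} with $I=(\eta_*/p,\eta_*)$, and let $\psi=\psi_\infty$. The supremum of $\xi-\psi^{-1}(\log(M/|Jq_j|))$ over $\R^2$ is finite because $\gamma_+<\eta_*$. After translating $q_j$ in $\xi$ and $t$, we may assume that
\[
|Jq_j(\xi,t)|\le M\min\{1,e^{-\psi(\xi)}\}\ \text{ on }\R^2,\qquad|Jq_j(\zeta_j,0)|\ge Me^{-\psi(\zeta_j+1)}
\]
for some $\zeta_j\ge-1$. Lemma~\ref{l:contact} with $B=\infty$ gives $\zeta_j\le Z$ for large $j$. A subsequence of $q_j$ thus converges to a nonzero bounded entire solution of the limiting equation. Since $p\gamma_->\eta_*$, the functions $f_j=e^{\eta_*\xi}N_j(Jq_j)$ satisfy $|f_j|\le Ce^{-\kappa|\xi|}$. It remains to bound $v_j=e^{\eta_*\xi}q_j$. All constants below are independent of $j$.

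\emph{Reflection.} Put $\epsilon=c_j-\cl>0$ and $K(x,s)=e^{\eta_*x}G(x+\cl s,s)$. Then \eqref{e:entire} reads
\begin{equation}\label{e:v}
v_j(\xi,t)=\int_0^\infty\!\!\int_\R e^{-\eta_*\epsilon s}K(\xi-y+\epsilon s,s)\,f_j(y,t-s)\,dy\,ds .
\end{equation}
We have $K(x,s)=\frac1{2\pi}\int e^{-\ri kx}e^{s(A(z)-\cl z)}dk$ with $z=\eta_*+\ri k$. Let $\Pi_l=\Pi(\lambda_l,z_l)$. By Hypothesis~\ref{h:2}, the critical branch at $k=k_l+\theta$, with $\theta$ small, contributes
\[
e^{\ri\omega_ls-D_l\theta^2s}\big(\Pi_l+\theta B_l+s\theta^3B_l'\big)+O\big((\theta^2+s\theta^4+s^2\theta^6)e^{-\kappa\theta^2s}\big)
\]
to the matrix exponential, with constant matrices $B_l,B_l'$. All other contributions are exponentially small in $L^1(dk)$. Hence, uniformly in $x\in\R$ and for $s\ge1$,
\[
K(x,s)=\sum_le^{\ri(\omega_ls-k_lx)}\Big[s^{-1/2}\Phi_l\big(x/\sqrt s\big)\Pi_l+s^{-1}\Psi_l\big(x/\sqrt s\big)\Big]+O(s^{-3/2}),
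\]
where the $\Phi_l$ are even scalar Gaussians and the $\Psi_l$ are odd Schwartz functions. For any odd Schwartz function $\Psi$,
\begin{equation}\label{e:odd}
\sup_x\int_0^\infty s^{-1}|\Psi(x/\sqrt s)|\,ds=2\int_0^\infty|\Psi(a)|\,\frac{da}a<\infty .
\end{equation}

Insert the expansion into \eqref{e:v}. The range $s\le1$ and the remainder contribute $O(1)$. Deleting $\epsilon s$ from the arguments of $\Phi_l$ and $\Psi_l$ costs at most $C\int_0^\infty\epsilon e^{-\eta_*\epsilon s}ds\le C$. After that, the terms with $\Psi_l$ are $O(1)$ by \eqref{e:odd}. Deleting $y$ from the argument of $\Phi_l$ costs at most $C\int|y|e^{-\kappa|y|}dy$, by \eqref{e:odd} applied to $\Phi_l'$. We arrive at
\[
v_j(\xi,t)=\sum_le^{-\ri k_l\xi}a_l(\xi,t)\,e_l(z_l)+O(1),\qquad a_l(\xi,t)=\int_1^\infty e^{-\eta_*\epsilon s}s^{-1/2}\Phi_l(\xi/\sqrt s)\,b_l(s,t)\,ds,
\]
with scalar functions $|b_l|\le C$. Each $a_l$ is even in $\xi$, and $|\partial_\xi a_l|\le C$ by \eqref{e:odd}.

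For $\xi\le0$ we have $|v_j|\le M$. Together with the Lipschitz bound, this gives
\[
\Big|\sum_le^{-\ri k_l(\xi+\xi')}a_l(\xi,t)\,e_l(z_l)\Big|\le C\qquad\text{for }\xi\le0,\ \xi'\in[-1,0].
\]
The functions $\xi'\mapsto e^{-\ri k_l\xi'}e_l(z_l)$ are linearly independent, because eigenvectors with the same $k_l$ belong to different eigenvalues. So $|a_l|\le C$ for $\xi\le0$, and by evenness for all $\xi$. Thus $|v_j|\le C$, and \eqref{e:pure} follows in the limit.
\end{proof}

\section{Applications}\label{s:app}

\paragraph{The complex Ginzburg--Landau equation.}
\begin{proof}[Proof of Corollary~\ref{c:cgl}]
We are in case (A), with $\Lambda(\eta)=1+(1+a^2)\eta^2$ and $\cl=2\sqrt{1+a^2}$. Boundedness of solutions is well known, and we recall the argument. With $\varrho=\operatorname{sech}(x-y)$, we have $\frac d{dt}\int\varrho|u|^2\le C\int\varrho|u|^2-2\int\varrho|u|^4$. So $u$ is bounded in $L^2$ on unit intervals, uniformly in space and time, and $|u|^3$ has integral at most $C\|u\|_0$ on such intervals. Duhamel's formula over a time $\tau\le1$ gives $\|u(t)\|_0\le C\tau^{-1/2}+C\tau^{1/2}\sup_{s\le t}\|u(s)\|_0$. For small $\tau$ this bounds $u$.

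The cubic term does not increase the weighted $L^2$ norm, so $\|e^{\eta_*x}u(t)\|_{L^2}\le Ce^{\cl\eta_*t}$ by Plancherel's theorem. As $u_x$ is bounded for $t\ge1$, this gives $X_\eps(t)\le\cl t+C_\eps$. The solution is not pushed, and Theorem~\ref{t:dich} shows that it is pulled.
\end{proof}

Even for $a=b=0$, front selection from complex step-like data is listed as a conjecture in \cite{review}. The corollary settles the part of that conjecture which concerns the speed.

\paragraph{Fourth-order equations.}
Case (A) covers the extended Fisher--KPP equation $u_t=-\gamma u_{xxxx}+u_{xx}+f(u)$ studied in \cite{AHS}, for all $\gamma>0$ and all $f\in C^2$ with $f(0)=0<f'(0)$. This includes the oscillatory regime. It also covers the Kuramoto--Sivashinsky equation $u_t=-u_{xxxx}-u_{xx}-uu_x$, where Theorem~\ref{t:lower} needs no bound on the turbulent wake.

\paragraph{Reaction-diffusion systems.}
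Consider $u_t=Du_{xx}+f(u)$ with $D$ positive and diagonal, $f\in C^2$, $f(0)=0$, and $f'(0)$ unstable. Case (C) applies whenever Hypothesis~\ref{h:1} holds. In the following two situations, Hypothesis~\ref{h:1} holds and Lemma~\ref{l:geom} gives Hypothesis~\ref{h:3}, so that the step data $v\mathbf 1_{\{x<0\}}$ are admissible for all $v$ with $e_\mathrm{ad}v\neq0$.
\begin{itemize}
\item $D=dI$, and an eigenvalue $\mu_1$ of $f'(0)$ with maximal real part is simple. It may be complex. The maximum in \eqref{e:Lambda} is attained along $z=\eta$, $\lambda=d\eta^2+\mu_1$.
\item $f'(0)$ is irreducible with nonnegative off-diagonal entries. Then $G\ge0$, so $\Lambda(\eta)$ is the simple Perron eigenvalue of $D\eta^2+f'(0)$. The nonlinear system need not preserve order or positivity.
\end{itemize}

\paragraph{The role of the hypotheses.}
Hypothesis~\ref{h:1} cannot be reduced to $\Lambda(0)>0$. For the decoupled system $u_t=u_{xx}+u-u^3$, $v_t=dv_{xx}-v$ with $d>3$, the minimum of $\Lambda(\eta)/\eta$ lies at a corner and exceeds $2$, but compactly supported data spread no faster than $2$. A more subtle example of slow invasion is given in \cite{HS}.

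The exceptional set in (C) cannot be removed, and the support condition in (A) cannot be replaced by an exponential rate that is independent of $N$. For $\theta>1$ and $k=(\theta^2-1)^{-1/2}$, the pulse of Hocking and Stewartson \cite{HoSt},
\[
u=k\,e^{2\ri\theta k^2t}\operatorname{sech}(kx)^{1+\ri\theta},\qquad\text{solves}\qquad u_t=u_{xx}+u+(1+\ri\theta)(2+\ri\theta)|u|^2u .
\]
It does not spread, although its decay rate $k$ can be arbitrarily large. By Theorem~\ref{t:lower}, cutting off its tail, however far out, leads to blow-up or to invasion at speed at least $2$.

Finally, the proof of Theorem~\ref{t:lower} uses only the size of $N$, so it allows $N$ to depend on $(x,t)$. In that class the threshold in Hypothesis~\ref{h:3} is sharp. Consider
\[
u_t=d(u_{xx}-u),\qquad v_t=v_{xx}+v+a(x,t)u^2,\qquad u_0=v_0=\mathbf 1_{\{x<0\}},
\]
with $a$ bounded. Here $\cl=2$ and $p=2$. For $d<2$, Hypothesis~\ref{h:3} holds on the branch $\lambda=z^2+1$, and the lower bound holds for every $a$. For $d>2$, let $v_\mathrm{lin}$ be the solution with $a=0$, and let $\chi(t)$ decrease smoothly from $1$ to $0$ on $[1,2]$. Comparing Gaussian tails shows that $a=\chi'v_\mathrm{lin}/u^2$ is bounded. With this choice $v=\chi v_\mathrm{lin}$, and the solution tends to zero. The mechanism is a quadratic resonance of the kind studied in \cite{FHS}.

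\section{Discussion}

Under our hypotheses, the classification into pushed and pulled invasion is exhaustive, and an upper bound by $\cl$ is enough to determine the speed. Theorems~\ref{t:sel} and~\ref{t:trans} also give a global basis for the strategy of \cite{AHS}: a selected coherent front has either the linear speed or a steep tail, and pushed speeds can approach $\cl$ only where an entire solution obeys a purely exponential bound.

Several questions remain open. Our results concern the invaded region and not the position of a level set at each instant. In the pushed case we identify only an upper limit of $X_\eps(t)/t$. We do not show that the entire solutions in Theorems~\ref{t:dich} and~\ref{t:trans} are coherent, and we do not address logarithmic corrections or the state selected in the wake. Lastly, we do not know whether Hypothesis~\ref{h:3} can be dropped for autonomous systems with generic step-like data. The last example shows that a proof would have to use more than the size of the nonlinearity.

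\end{document}
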